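\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,booktabs,float}
\usepackage{algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\roabp}{\mathsf{roABP}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
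\newcommand{\bc}{\mathbf c}

\title{PIT and Reconstruction for Constant-Depth Circuits\\ over Read-Once Branching Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider polynomial identity testing (PIT) and reconstruction for
\[
   f=\sum_{i=1}^r\alpha_if_i^{\,d},
\]
where the $f_i$ are read-once oblivious algebraic branching programs ($\roabp$s) in a common, known order. Kaplan, Shpilka and Tal gave quasipolynomial algorithms when $d$ is large compared to $r$, and when $r$ is polylogarithmic. In characteristic zero we remove these restrictions. Moreover, we replace the sum of powers by an \emph{arbitrary constant-depth circuit}. For such circuits over $\roabp$s we obtain:
\begin{itemize}
\item Explicit hitting sets of quasipolynomial size, with no bound on any fan-in.
\item Non-adaptive, nonproper reconstruction. From its values on the hitting set, the polynomial can be evaluated anywhere in deterministic quasipolynomial time. With randomness, one also obtains a quasipolynomial-size circuit for it.
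\end{itemize}
The model is exponentially stronger than constant-depth circuits. The usual route from hardness to randomness does not apply to it, since that route destroys the read-once property. Instead, we prove an exponential lower bound for constant-depth circuits whose inputs are arbitrary polynomials in either of two sets of variables. We use this bound to recycle the seed of a generator by adding a low-rank matrix to it, and to undo the recycling by an eigenvalue computation.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\cC$ be a class of polynomials for which identity testing and reconstruction are understood. What can be done for
\begin{equation}\label{eq:model}
   f=\sum_{i=1}^r\alpha_if_i^{\,d},\qquad f_i\in\cC\,?
\end{equation}
Kaplan, Shpilka and Tal~\cite{KST26} studied this question. Their main examples for $\cC$ are sparse polynomials and, more generally, $\roabp$s. If $d+1\ge(r-1)^2$, the polynomial ABC theorem makes the powers of non-associate polynomials linearly independent, and hitting sets for the inner class lift to~\eqref{eq:model}. For a larger threshold, so does reconstruction. Below the threshold they expand each power into a wider $\roabp$, and the resulting bounds are quasipolynomial when $r$ is polylogarithmic.

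This leaves open the case in which $r$ and $d$ are both polynomially large and $d$ is below the threshold. Neither method reaches it. The powers can satisfy nontrivial linear relations, and a single power of a small $\roabp$ can require exponential width~\cite{ADHLST25}. When the $f_i$ are sparse, this is the case of general depth-$4$ powering circuits, which is where depth reduction places the difficulty of PIT. When the $f_i$ are $\roabp$s, the model contains iterated matrix multiplication, and so lies outside the reach of any result on constant-depth circuits.

In this paper we treat all $r$ and $d$ by one argument. The argument uses only that the circuit above the $f_i$ has constant depth.

\subsection{Our results}

Throughout, $\F$ has characteristic zero. A \emph{width-$w$ $\roabp$} in the order $x_1,\dots,x_n$ computes an entry of a product $M_1(x_1)\cdots M_n(x_n)$, where $M_i$ is a $w\times w$ matrix of polynomials in $x_i$.

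A \emph{circuit over} a set of polynomials is a directed acyclic graph whose leaves are labeled by members of that set. A sum gate computes any linear combination of its children. A product gate computes any product of positive powers of its children. The \emph{size} is the number of gates, leaves included. The \emph{product-depth} is the largest number of product gates on a path.

\begin{definition}\label{def:class}
$\cC(n,S,\Delta)$ is the class of polynomials in $\F[x_1,\dots,x_n]$ of total degree at most $S$ that have a circuit of size at most $S$ and product-depth at most $\Delta$ over width-$S$ $\roabp$s in the order $x_1,\dots,x_n$.
\end{definition}

\begin{theorem}[Lifting theorem]\label{thm:main}
Let $S\ge\max\{n,4\}$ and $\Delta\ge1$. There is a bound
\[
   T=\exp\!\big((\log S)^{2^{O(\Delta)}}\big)
\]
and a set $\cH\subseteq\Z^n$ of size at most $T$, constructible deterministically in time $T$, such that the following hold for every $f\in\cC(n,S,\Delta)$.
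\begin{enumerate}
\item[\textup{(i)}] \textbf{PIT.} If $f\ne0$, then $f$ is nonzero at some point of $\cH$.
\item[\textup{(ii)}] \textbf{Deterministic reconstruction.} Given the values of $f$ on $\cH$ and any point $\ba\in\F^n$, a deterministic algorithm computes $f(\ba)$ in time $T$.
\item[\textup{(iii)}] \textbf{Recovering a circuit.} Given the values of $f$ on $\cH$, a randomized algorithm runs in time $T$ and, with probability at least $3/4$, outputs an arithmetic circuit for $f$.
\end{enumerate}
\end{theorem}

For constant $\Delta$, the bound $T$ is quasipolynomial. Parts (i) and (ii) also hold for the border of the class (Remark~\ref{rem:border}).

\subsubsection{Applications to sums of powers}

\begin{corollary}[Sums of powers of $\roabp$s]\label{cor:powers}
Let $f$ be as in \eqref{eq:model}, where the $f_i$ are width-$w$ $\roabp$s of individual degree at most $\delta$ in a common known order. For \emph{all} $r,d,w,\delta$, the conclusions of Theorem~\ref{thm:main} hold with $T=\exp(\polylog(nrdw\delta))$.
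\end{corollary}

Table~\ref{tab:compare} compares this and the other applications in Section~\ref{sec:applications} with \cite{KST26}.

\begin{table}[H]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{p{4.1cm}lp{5.8cm}l}
\toprule
\textbf{Inner class} & \textbf{Task} & \textbf{Main range in \cite{KST26}} & \textbf{Here}\\
\midrule
sparse, or $\roabp$ in a known order, or any-order $\roabp$ & PIT & $d+1\ge(r-1)^2$, or $r=\polylog n$ & all $r,d$\\
the same & reconstruction & $d>(r+1)^4\max_i\deg f_i$, or $r=\polylog n$ with a condition on $\delta$ & all $r,d$\\
$\Sigma^s\Pi\Sigma$ & PIT & $s=\polylog n$, and either $d+1\ge(r-1)^2$ or $r=O(1)$ & all $r,d,s$\\
constant-depth over $\roabp$s & both & not treated & all $r,d$\\
\bottomrule
\end{tabular}
\caption{Ranges in which the bounds for \eqref{eq:model} are quasipolynomial. All parameters are at most $\poly(n)$.}
\label{tab:compare}
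\end{table}

Our results do not replace those of \cite{KST26} for large $d$. There, their reconstruction is proper, and several of their bounds are polynomial. Our reconstruction is nonproper, and our power of $\log S$ is large. We also need characteristic zero and a known common order. Leaves in unknown or different orders remain open.

\subsubsection{A lower bound for two-party circuits}

Theorem~\ref{thm:main} rests on a lower bound for the following model.

\begin{definition}
Let $V,U$ be disjoint sets of variables. A \emph{two-party circuit of rank $w$} is a circuit over the polynomials of the form $\sum_{t=1}^wa_t(V)\,b_t(U)$. The polynomials $a_t,b_t$ are arbitrary.
\end{definition}

Let $P_h$ be the iterated matrix multiplication polynomial of degree $h$ and width $3h$. Section~\ref{sec:hard} assigns each of its $h$ matrices to $V$ or to $U$.

\begin{theorem}\label{thm:lower}
Fix $\Delta$. If a two-party circuit of size $s$, rank $w$ and product-depth $\Delta$ computes $P_h$, then
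$sw\ge\exp\big(\Omega(h^{1/(2\cdot4^\Delta)})\big)$.
\end{theorem}

An ordinary circuit is a two-party circuit of rank one. On the other hand, $P_h$ has a $\roabp$ of width $6h$ that reads the matrices one after another. So the class in Theorem~\ref{thm:main} is exponentially stronger than constant-depth circuits.

\subsection{Related work}

\paragraph{Sums of powers.}
The closest work is \cite{KST26}, which extends \cite{ST26}. Forbes~\cite{For15} gave quasipolynomial hitting sets for sums of powers of constant-degree polynomials. For powers of linear forms, polynomial size was reached recently~\cite{BLMSSS26}. The algorithm of Garg, Kayal and Saha~\cite{GKS20} learns sums of powers of low-degree forms under a non-degeneracy condition. We make no such assumption.

\paragraph{Constant-depth circuits.}
Limaye, Srinivasan and Tavenas~\cite{LST21} proved superpolynomial lower bounds for constant-depth circuits. Combined with \cite{KI04,CKS19}, these give hitting sets of subexponential size. Andrews and Forbes~\cite{AF22} obtained subexponential size from low-rank matrices, by embedding branching programs in the ideal of minors. These are the best published bounds we know, even when every leaf is a variable; see the discussion in \cite{BKRRSS26}.

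OpenAI~\cite{OAI26} proved an $n^{\Omega(\sqrt n)}$ lower bound for homogeneous depth-five circuits computing iterated matrix multiplication. We take two ideas from that work. One is to turn a polynomial into an operator that differentiates in some variables and multiplies by the others. The other is to bound the rank of this operator from below by two trace moments. The use of unbalanced weights goes back to \cite{LST21}; see also \cite{AGKST23}. Expanding a product through power sums is a standard device~\cite{SW01,LST21}. We give all the proofs we need, since we allow non-homogeneous circuits, any depth, and arbitrary one-party inputs.

\paragraph{Branching programs and communication.}
Forbes and Shpilka~\cite{FS13} gave quasipolynomial hitting sets for a single $\roabp$ in a known order by recursively merging seeds. Their merging step relies on low rank across a cut, and a power of a $\roabp$ does not have this property. Our recursion follows the generator of Impagliazzo, Nisan and Wigderson~\cite{INW94}, with the low-rank matrices of \cite{AF22} in place of an expander. Two-party circuits are an algebraic analogue of the communication polynomial hierarchy~\cite{BFS86}. Boolean formulas with low-communication leaves were studied in \cite{KKLMO20}. Deriving learning algorithms from lower bounds is the theme of \cite{CIKK16,GKS20}.

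\subsection{Proof overview}

\paragraph{Why the usual approach fails.}
The generator of \cite{KI04} replaces each $x_i$ by a function of a short seed. A $\roabp$ then reads the seed $n$ times and becomes a general branching program, for which no sufficient lower bound is known. We therefore shorten the seed one cut at a time. At each step the only thing we use about a leaf is its low rank across that cut.

\paragraph{Merging two seeds.}
Suppose that a generator $G$ works for each half of the variables, and that its seed is an $m\times m$ matrix. Then $F(X,X')=f(G(X),G(X'))$ is nonzero and has a small two-party circuit. We show that
\[
   F(X,X+AB)\ne0,
\]
where $A$ is $m\times\rho$, $B$ is $\rho\times m$, and $\rho=\polylog S$. The triple $(X,A,B)$ fits in a matrix of side $m+\rho$. After $\log n$ steps the seed still has polylogarithmic length.

\paragraph{The rank test.}
We construct a linear map $M$ from polynomials to $R\times R$ matrices. It sends $P_h$ to the identity, and it sends every small two-party circuit to a matrix of rank less than $R/2$. Here $h=\polylog S$, so $R$ is quasipolynomial.

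\paragraph{Decoding.}
Suppose that we know $F(X,X+Z)$ for all $Z$ of rank at most $k$, where $k\ge\rho$. Fix such a $Z$ and a rank-one direction $E$. Among the matrices of rank at most $k$, there is a family through $Z$ of the form
\[
   Z+(\text{linear in }y)+P_h(y)\,E .
\]
Along this family, the degree-$h$ part of $F$ is that of a small two-party circuit plus $c\cdot P_h$, where $c$ is the unknown derivative of $F$ in direction $E$. Applying $M$ gives a known matrix that equals $cI$ plus a matrix of rank less than $R/2$. So $c$ is its majority eigenvalue. Repeating this gives all derivatives in direction $E$, and hence $F$ on differences of rank $k+1$. This one argument proves both PIT and reconstruction.

\subsection{AI disclosure}
The proofs and the text of this paper were produced by an AI model.

\subsection{Notation}
Logarithms of real numbers are to base $2$, and $[n]=\{1,\dots,n\}$. For a statement $\mathcal E$, we write $\mathbf 1[\mathcal E]$ for $1$ if it holds and $0$ otherwise. For a power series $f$ in $V\cup U$, we write $f_{i,j}$ for its component of degree $i$ in $V$ and degree $j$ in $U$. We call $(i,j)$ the \emph{bidegree} of this component.

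\subsection{Conventions}
Running times count field operations and zero tests. Remark~\ref{rem:bits} covers bit complexity over $\Q$. A polynomial is \emph{given densely} if all its coefficients are listed. If it has $v$ variables and degree at most $D$, then we can pass between this list and its values on $\{0,\dots,D\}^v$ in time $(D+1)^{O(v)}$. We use this form of interpolation freely.

\subsection{Organization}
Section~\ref{sec:test} constructs the rank test and proves Theorem~\ref{thm:lower}. Section~\ref{sec:merge} gives the merging step and its decoder. Section~\ref{sec:lifting} proves Theorem~\ref{thm:main}, and Section~\ref{sec:applications} lists the applications.

\section{A Rank Test for Two-Party Circuits}\label{sec:test}

The goal of this section is the following statement. It is all that later sections use about two-party circuits.

\begin{theorem}[Rank test]\label{thm:test}
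Given $S'\ge4$ and $\Delta\ge1$, one can compute an integer $h=(\log S')^{2^{O(\Delta)}}$ with $h\ge3$, an integer $R\ge1$, and a linear map $M:\F[V,U]\to\F^{R\times R}$ with rational coefficients. Here $V\cup U$ is the set of variables of $P_h$. The computation is deterministic and takes time $2^{\poly(h)}$. The map satisfies:
\begin{enumerate}
\item $M(g)$ depends only on the homogeneous part of $g$ of degree $h$.
\item $M(P_h)=I$.
\item $\rank M(g)<R/2$ whenever $g$ has a two-party circuit of size and rank at most $S'$ and product-depth at most $\Delta$.
\end{enumerate}
\end{theorem}

\subsection{The weighted rank}

Let $W_{a,b}\subseteq\F[V,U]$ be the space of polynomials of bidegree $(a,b)$. It is zero if $a<0$ or $b<0$. For $g\in\F[V,U]$, let $T_g$ be the operator obtained from $g$ by replacing each $y\in V$ by $\partial/\partial y$, and each $y\in U$ by multiplication by $y$. These operators commute, so $T_{fg}=T_fT_g=T_gT_f$. If $g$ has bidegree $(i,j)$, then $T_g$ maps $W_{a,b}$ to $W_{a-i,b+j}$.

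Put $p=1/2$, $q=2^{-\sqrt2}$, and
\[
   \pi(a,b)=(1-p)^{|V|}(1-q)^{|U|}\,p^aq^b,\qquad \omega(i,j)=i-\sqrt2\,j .
\]
Then
\begin{equation}\label{eq:pi}
   \sum_{a,b}\pi(a,b)\dim W_{a,b}=1,\qquad \pi(a,b)=2^{-\omega(i,j)}\,\pi(a-i,b+j).
\end{equation}
For nonnegative integers $i,j$, not both zero, the integer $i^2-2j^2$ is nonzero. Hence
\begin{equation}\label{eq:gap}
   |\omega(i,j)|=\frac{|i^2-2j^2|}{i+\sqrt2\,j}\ge\frac1{\sqrt2\,(i+j)} .
\end{equation}

\begin{definition}
For $g$ of bidegree $(i,j)$, write $\omega(g)=\omega(i,j)$ and set
\[
   \rk(g)=\sum_{a,b}\pi(a,b)\,\rank\big(T_g|_{W_{a,b}}\big),\qquad
   \nu(g)=2^{\omega(g)/2}\rk(g).
\]
For a power series $f$, set $\nu_e(f)=\sum_{i+j=e}\nu(f_{i,j})$.
\end{definition}

The measure $\nu_e$ is subadditive. It is unchanged by nonzero scalar multiples and by field extensions. If $f\in\F[\varepsilon][V,U]$, then $\nu_e(f|_{\varepsilon=0})\le\nu_e(f)$, where the right side is computed over $\F(\varepsilon)$. Each of these follows from the same property of matrix rank.

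\begin{lemma}\label{lem:product}
For bihomogeneous $f,g$ we have $\nu(fg)\le\nu(f)\,2^{-|\omega(g)|/2}$. In particular,
\[
   \nu(fg)\le\nu(f)\qquad\text{and}\qquad\nu(fg)\le2^{-(|\omega(f)|+|\omega(g)|)/2}.
\]
\end{lemma}

\begin{proof}
Let $g$ have bidegree $(i,j)$. Writing $T_{fg}=T_gT_f$ gives $\rk(fg)\le\rk(f)$. Writing $T_{fg}=T_fT_g$ bounds the rank on $W_{a,b}$ by the rank of $T_f$ on $W_{a-i,b+j}$. By \eqref{eq:pi}, this gives $\rk(fg)\le2^{-\omega(g)}\rk(f)$. Multiplying the smaller of the two bounds by $2^{(\omega(f)+\omega(g))/2}$ proves the first claim. For the last claim, apply the first one twice and use $\nu(1)=1$.
\end{proof}

\subsection{The weighted rank of a two-party circuit}

We first bound the effect of a single power, or of any other univariate function.

\begin{lemma}\label{lem:univariate}
Let $f$ be a power series in $V\cup U$ with $f(0)=0$. Let $\varphi\in\F[[z]]$, and let $\tau,e\ge1$ be integers. Then
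\[
   \nu_e(\varphi(f))\le(e+1)\sum_{\tau<e'\le e}\nu_{e'}(f)+(e+1)^4\,2^{-e/(3\tau^2)} .
\]
\end{lemma}

\begin{proof}
Write $f=f_++f_-+f_>$. Here $f_>$ collects the components of degree more than $\tau$. The remaining components go to $f_+$ or $f_-$ according to the sign of $\omega$, which is nonzero by \eqref{eq:gap}. There are a power series $g$ and univariate power series $\psi_k$ such that
\[
   \varphi(f)=f_>\cdot g+\sum_{k\ge0}f_+^k\,\psi_k(f_-).
\]

The component of $f_>g$ of bidegree $(i,j)$ is $\sum_{i',j'}(f_>)_{i',j'}\,g_{i-i',j-j'}$. If $i+j=e$, then by Lemma~\ref{lem:product} its measure is at most $\sum_{\tau<e'\le e}\nu_{e'}(f)$. There are $e+1$ such bidegrees. This accounts for the first term.

By \eqref{eq:gap}, a monomial of $f_+$ of degree $e'\le\tau$ has $\omega\ge1/(\sqrt2e')\ge e'/(\sqrt2\tau^2)$. Degree and $\omega$ both add under multiplication. So every nonzero component of $f_+^k$ of degree $e'$ has $\omega\ge e'/(\sqrt2\tau^2)$. Likewise, every nonzero component of $\psi_k(f_-)$ of degree $e''$ has $\omega\le-e''/(\sqrt2\tau^2)$. If $e'+e''=e$, then Lemma~\ref{lem:product} bounds the measure of the product of two such components by
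\[
   2^{-e/(2\sqrt2\tau^2)}\le2^{-e/(3\tau^2)}.
\]
At most $e+1$ values of $k$ contribute in degree $e$. There are $e+1$ total bidegrees, and each splits into two bidegrees in at most $(e+1)^2$ ways. This accounts for the second term.
\end{proof}

\begin{proposition}\label{prop:upper}
Let $\Lambda\ge1$ and $h\ge(6\Lambda^2)^{4^\Delta}$ be integers, and put $K=(h+1)^4$. If $f$ has a two-party circuit of size $s$, rank $w$ and product-depth at most $\Delta$, then
\[
   \nu_h(f)\le w\,(2sK)^{2\Delta+1}\,2^{-\Lambda}.
\]
\end{proposition}

\begin{proof}
Call a power series $g$ \emph{$(\tau,\kappa)$-thin} if $\nu_e(g)\le\kappa2^{-\Lambda}$ for all $e$ with $\tau<e\le h$. We use three facts.
\begin{enumerate}
\item[(a)] A leaf is $(2\Lambda,wK)$-thin. Indeed, its $(i,j)$-component is a sum of $w$ products of a form of degree $i$ in $V$ and a form of degree $j$ in $U$. By Lemma~\ref{lem:product}, each product has measure at most $2^{-(i+\sqrt2j)/2}\le2^{-(i+j)/2}$.
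\item[(b)] A linear combination of at most $s$ series that are $(\tau,\kappa)$-thin is $(\tau,s\kappa)$-thin.
\item[(c)] If $g$ is $(\tau,\kappa)$-thin, $g(0)=0$ and $\kappa\ge1$, then every $\varphi(g)$ is $(3\Lambda\tau^2,2K\kappa)$-thin. This follows from Lemma~\ref{lem:univariate}.
\end{enumerate}
Define $\tau_k$ by $3\Lambda\tau_k=(6\Lambda^2)^{4^k}$, and put $\kappa_k=w(2sK)^{2k+1}$. Then $\tau_0=2\Lambda$, and two applications of $\tau\mapsto3\Lambda\tau^2$ take $\tau_k$ to $\tau_{k+1}$. We show by induction that every gate of product-depth at most $k$ is $(\tau_k,\kappa_k)$-thin. For $k=0$ this follows from (a) and (b).

Consider a product gate $\prod_ig_i^{n_i}$ of product-depth at most $k+1$. It has at most $s$ children, and each is $(\tau_k,\kappa_k)$-thin. Over $\F(\varepsilon)$, put $\tilde g_i=(g_i-g_i(0))/(g_i(0)+\varepsilon)$. These polynomials have no constant term and are also $(\tau_k,\kappa_k)$-thin. As formal power series,
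\[
   \prod_i(g_i+\varepsilon)^{n_i}=\prod_i(g_i(0)+\varepsilon)^{n_i}\cdot\exp\Big(\sum_in_i\ln(1+\tilde g_i)\Big).
\]
Applying (c), (b) and (c) shows that the left side is $(\tau_{k+1},4sK^2\kappa_k)$-thin. Setting $\varepsilon=0$ gives the same bound for the product gate.

Every gate of product-depth at most $k+1$ is a linear combination of at most $s$ leaves and product gates of this kind. By (b), it is $(\tau_{k+1},\kappa_{k+1})$-thin. This completes the induction. The proposition follows because $\tau_\Delta<h$.
\end{proof}

\subsection{The hard polynomial}\label{sec:hard}

For $h\ge3$, put $N=3h$ and
\[
   P_h=\sum_{i_1,\dots,i_{h-1}\in[N]}
   y^{(1)}_{i_1}\,y^{(2)}_{i_1,i_2}\cdots y^{(h-1)}_{i_{h-2},i_{h-1}}\,y^{(h)}_{i_{h-1}} .
\]
We call the variables $y^{(t)}$ \emph{layer $t$}, and assign the layers in order. If $\omega_1+\dots+\omega_{t-1}\le0$, we put layer $t$ in $V$ and set $\omega_t=1$. Otherwise we put it in $U$ and set $\omega_t=-\sqrt2$.

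By induction, every prefix sum of the $\omega_t$ lies in $(-\sqrt2,1]$. So $\omega(P_h)>-\sqrt2$, and the sum of the $\omega_t$ over any interval is less than $3$.

\begin{lemma}\label{lem:hard}
$\rk(P_h)\ge1/44$. Consequently, $\nu(P_h)\ge1/88$.
\end{lemma}

\begin{proof}
In the monomial bases $T_{P_h}$ has integer entries, so we may compute its ranks over $\mathbb R$. Make the monomials orthogonal, with $\|\prod_yy^{k_y}\|^2=\prod_yk_y!$. Then $\partial/\partial y$ is adjoint to multiplication by $y$.

Choose a random monomial with independent exponents $k_y$, where
\[
   \Pr[k_y=k]=(1-p)p^k\quad(y\in V),\qquad \Pr[k_y=k]=(1-q)q^k\quad(y\in U).
\]
A given monomial of bidegree $(a,b)$ has probability $\pi(a,b)$. For an operator $\Theta$, let $\langle\Theta\rangle$ be the expectation of its diagonal entry at this monomial. All diagonal entries below are polynomials in the exponents, so the expectations exist.

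Take $\Theta=T_{P_h}^*T_{P_h}$. It preserves each $W_{a,b}$, and there it is positive semidefinite and has the same rank as $T_{P_h}$. On each $W_{a,b}$ we have $(\tr\Theta)^2\le\rank\Theta\cdot\tr\Theta^2$. Summing with weights $\pi(a,b)$ and applying Cauchy--Schwarz gives
\begin{equation}\label{eq:moment}
   \rk(P_h)\ge\langle\Theta\rangle^2/\langle\Theta^2\rangle .
\end{equation}

Let $y_1,\dots,y_4$ be variables of layer $t$, and write $T_i=T_{y_i}$. Put $\mu_t=1$ if the layer is in $V$, and $\mu_t=1/(1-q)$ if it is in $U$. We claim that
\begin{align}
   \langle T_1^*T_2\rangle&=\mu_t\,\mathbf 1[y_1=y_2],\label{eq:two}\\
   \langle T_1^*T_2T_3^*T_4\rangle&=\mu_t^2\big(\mathbf 1[y_1=y_2,\ y_3=y_4]+2^{\omega_t}\,\mathbf 1[y_1=y_4,\ y_2=y_3]\big).\label{eq:four}
\end{align}
If no indicator on the right equals $1$, then the operator changes the exponent vector and has zero diagonal. In the other cases the diagonal entries and their means are as follows, where $k_i=k_{y_i}$.
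\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|ll|ll}
 & \text{entry in }V & \text{mean} & \text{entry in }U & \text{mean}\\\hline
\eqref{eq:two},\ y_1=y_2 & k_1 & 1 & k_1+1 & \mu_t\\
\eqref{eq:four},\ y_1=y_2\ne y_3=y_4 & k_1k_3 & 1 & (k_1+1)(k_3+1) & \mu_t^2\\
\eqref{eq:four},\ y_1=y_4\ne y_2=y_3 & k_1(k_2+1) & 2 & (k_1+1)k_2 & q\mu_t^2\\
\eqref{eq:four},\ \text{all equal} & k_1^2 & 3 & (k_1+1)^2 & (1+q)\mu_t^2
\end{array}
\]
This proves the claim, because $2^{\omega_t}$ equals $2$ in $V$ and $q$ in $U$.

Now expand $\Theta$ as a sum over pairs of monomials of $P_h$. Different layers use different variables, so each expectation factors over the layers. By \eqref{eq:two},
\[
   \langle\Theta\rangle=N^{h-1}\prod_t\mu_t .
\]
Expand $\Theta^2$ over quadruples in the same way. Let $J\subseteq[h]$ be the set of layers in which we take the second term of \eqref{eq:four}. For each $t<h$, the four copies of the index $i_t$ are constrained by layers $t$ and $t+1$. If these layers are both in $J$ or both outside it, then the copies have $N^2$ joint values. Otherwise all four copies must agree, and they have $N$ joint values. Let $c(J)$ be the number of $t$ of the second kind. Then
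\[
   \frac{\langle\Theta^2\rangle}{\langle\Theta\rangle^2}=\sum_{J\subseteq[h]}2^{\sum_{t\in J}\omega_t}\,N^{-c(J)} .
\]
There are $2\binom{h-1}{c}$ sets $J$ with $c(J)=c$. Each is a disjoint union of at most $c/2+1$ intervals, so $2^{\sum_{t\in J}\omega_t}\le8^{c/2+1}\le8\cdot3^c$. The sum is therefore at most
\[
   16\,(1+3/N)^{h-1}=16\,(1+1/h)^{h-1}<44 .
\]
By \eqref{eq:moment}, $\rk(P_h)\ge1/44$. The bound on $\nu$ follows from $\omega(P_h)>-\sqrt2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $h$ be large, and take $\Lambda=\lfloor(h^{1/4^\Delta}/6)^{1/2}\rfloor$. Proposition~\ref{prop:upper} and Lemma~\ref{lem:hard} give
$w\,(2s(h+1)^4)^{2\Delta+1}\ge2^\Lambda/88$.
\end{proof}

\subsection{Constructing the test}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
Let $\Lambda$ be the least positive integer such that, for $h=(6\Lambda^2)^{4^\Delta}$,
\begin{equation}\label{eq:Lambda}
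   S'\big(2S'(h+1)^4\big)^{2\Delta+1}2^{-\Lambda}<2^{-29}h^{-6}.
\end{equation}
Taking logarithms, it suffices that $\Lambda$ exceed a constant multiple of $\Delta\log S'+\Delta4^\Delta\log(2\Lambda)$. So $\Lambda\le2^{O(\Delta)}\log S'$ and $h=(\log S')^{2^{O(\Delta)}}$.

Let $R_{a,b}$ be the rank of $T_{P_h}$ on $W_{a,b}$. The random monomial in the proof of Lemma~\ref{lem:hard} has at most $9h^3$ exponents, each of mean at most $1$. By Markov's inequality, its degree exceeds $800h^3$ with probability less than $1/88$. Together with Lemma~\ref{lem:hard}, this gives
\[
   \sum_{0\le a,b\le800h^3}\pi(a,b)R_{a,b}\ge\frac1{88}.
\]
Compute all the ranks in this sum. The spaces involved have dimension $2^{\poly(h)}$. Choose the pair $(a,b)$ that maximizes $2^{-a-\lceil\sqrt2\,b\rceil}R_{a,b}$, and put $R=R_{a,b}$. This pair maximizes $\pi(a,b)R_{a,b}$ up to a factor of $2$. Hence
\[
   \pi(a,b)R\ge\frac1{176\,(801h^3)^2}>2^{-27}h^{-6}.
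\]

For $g\in\F[V,U]$, let $g_*$ be its component with the same bidegree as $P_h$. Fix $R$ rows and $R$ columns on which the matrix of $T_{P_h}|_{W_{a,b}}$, in the monomial bases, is invertible. Let $M_0(g)$ be the corresponding submatrix of $T_{g_*}|_{W_{a,b}}$, and define
\[
   M(g)=M_0(P_h)^{-1}M_0(g).
\]
Properties 1 and 2 are immediate. For $g$ as in Property 3, Proposition~\ref{prop:upper} and \eqref{eq:Lambda} give
\[
   \pi(a,b)\rank M(g)\le\rk(g_*)=2^{-\omega(P_h)/2}\nu(g_*)\le2\nu_h(g)<2^{-28}h^{-6}<\pi(a,b)R/2 .\qedhere
\]
\end{proof}

\section{Merging Two Seeds}\label{sec:merge}

Fix $S\ge4$ and $\Delta\ge1$. Let $h,R,M$ be given by Theorem~\ref{thm:test} for $S'=3S^3$. Write $P=P_h$ and
\[
   \rho=N(h-1)=3h(h-1).
\]
Let $X,X'$ be $m\times m$ matrices of variables. Call $F(X,X')$ \emph{admissible} if it has degree at most $2S^2$ and has a two-party circuit, for the partition $X\mid X'$, of size and rank at most $S$ and product-depth at most $\Delta$. For matrices of variables $A$ of shape $m\times k$ and $B$ of shape $k\times m$, put
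\[
   F^{[k]}(X,A,B)=F(X,X+AB).
\]

\begin{theorem}[Merging]\label{thm:merge}
Let $F$ be admissible. Given $F^{[\rho]}$ densely, Algorithm~\ref{alg:merge} outputs $F$ densely. It is deterministic and runs in time $S^{O((m+\rho)^2)}\,2^{\poly(h)}$. In particular, $F^{[\rho]}=0$ only if $F=0$.
\end{theorem}

\subsection{A family of low-rank matrices}

The next lemma is a Schur complement identity. We write $y$ for the variables of $P$.

\begin{lemma}\label{lem:family}
Let $k\ge\rho$, $A\in\F^{m\times k}$, $B\in\F^{k\times m}$ and $u,v\in\F^m$. There are explicit polynomial matrices $A(y),B(y)$ of the same shapes, with $A(0)=A$ and $B(0)=B$, such that
\[
   A(y)B(y)=AB+L_V+L_U+P(y)\,uv^{\mathsf T}.
\]
The entries of $L_V$ are linear forms in $V$, and those of $L_U$ are linear forms in $U$.
\end{lemma}

\begin{proof}
Index $\rho$ of the $k$ coordinates by pairs $(t,i)\in[h-1]\times[N]$. Define vectors $\bb,\bc$ of length $k$ and a $k\times k$ matrix $Q$ by
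\[
   \bb_{(1,i)}=y^{(1)}_i,\qquad
   Q_{(t-1,i),(t,i')}=y^{(t)}_{i,i'}\quad(2\le t\le h-1),\qquad
   \bc_{(h-1,i)}=y^{(h)}_i ,
\]
with all other entries zero. The matrix $Q$ is nilpotent. So $(I-Q)^{-1}$ has polynomial entries, and $\bb^{\mathsf T}(I-Q)^{-1}\bc=P$. Set
\[
   A(y)=A(I-Q)+u\bb^{\mathsf T},\qquad B(y)=B+(I-Q)^{-1}\bc\,v^{\mathsf T}.
\]
Multiplying out gives
\[
   A(y)B(y)=AB+\big(-AQB+A\bc\,v^{\mathsf T}+u\bb^{\mathsf T}B\big)+P\,uv^{\mathsf T}.
\]
The matrix in parentheses is linear in $y$. Let $L_V$ and $L_U$ be its parts in $V$ and in $U$.
\end{proof}

\subsection{Recovering one more derivative}

Fix an admissible $F$ and some $k\ge\rho$. Define polynomials $F_j$ and $\Phi_j$ by
\[
   F(X,X'+zE)=\sum_{j=0}^{2S^2}z^jF_j(X,X';E),\qquad
   \Phi_j(X,A,B,u,v)=F_j(X,X+AB;uv^{\mathsf T}).
\]
Both are taken to be zero for $j>2S^2$. Each $\Phi_j$ has degree at most $4S^2$. Moreover,
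\begin{equation}\label{eq:increment}
   \Phi_0=F^{[k]},\qquad
   \sum_j\Phi_j(X,A,B,u,v)=F^{[k+1]}\Big(X,\begin{pmatrix}A&u\end{pmatrix},\begin{pmatrix}B\\v^{\mathsf T}\end{pmatrix}\Big).
\end{equation}
So it is enough to compute $\Phi_{j+1}$ from $\Phi_j$.

\begin{lemma}\label{lem:step}
Give $X,A,B,u,v$ values in $\F$, and let $A(y),B(y),L_V,L_U$ be as in Lemma~\ref{lem:family}. Put
\[
   C=M\big(\Phi_j(X-L_V,A(y),B(y),u,v)\big),\qquad c=(j+1)\,\Phi_{j+1}(X,A,B,u,v).
\]
Then $\rank(C-cI)<R/2$.
\end{lemma}

\begin{proof}
Write $E=uv^{\mathsf T}$, and consider
\[
   g(y)=F_j(X-L_V,\ X+AB+L_U;\ E).
\]
By interpolation, $g$ is a linear combination of the polynomials
\[
   F(X-L_V,\ X+AB+L_U+zE),\qquad z=0,\dots,2S^2.
\]
In each of them the first argument depends only on $V$, and the second only on $U$. So $g$ has a two-party circuit of size at most $(2S^2+1)S+1\le3S^3$, rank at most $S$ and product-depth at most $\Delta$. Theorem~\ref{thm:test} gives $\rank M(g)<R/2$.

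It remains to show that $M(g)=C-cI$. Put $X(y)=X-L_V$. By Lemma~\ref{lem:family},
\[
   X+AB+L_U=X(y)+A(y)B(y)-P\cdot E .
\]
Taylor expansion in the direction $E$ therefore gives
\[
   g=\sum_{t\ge0}\binom{j+t}{j}(-P)^t\,\Phi_{j+t}\big(X(y),A(y),B(y),u,v\big).
\]
Recall that $P$ is homogeneous of degree $h$. The terms with $t\ge2$ contribute nothing in degree $h$. The term with $t=1$ contributes $-cP$, since $X(0)=X$, $A(0)=A$ and $B(0)=B$. The map $M$ sees only degree $h$, and $M(P)=I$. Hence $M(g)=C-cI$.
\end{proof}

The matrix $C$ determines $c$. Indeed, $c$ is a root of multiplicity more than $R/2$ of the characteristic polynomial $\chi$ of $C$, and there is only one such root. So
\[
   \gcd\big(\chi,\chi',\dots,\chi^{(\lfloor R/2\rfloor)}\big)
\]
is a positive power of $z-c$, from which $c$ can be read off. We call $c$ the \emph{majority eigenvalue} of $C$. Computing it takes time $\poly(R)$.

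\subsection{The decoding algorithm}

\begin{algorithm}[H]
\caption{\textsc{Unmerge}}\label{alg:merge}
\begin{algorithmic}[1]
\Require $F^{[\rho]}$, given densely, for an admissible $F$.
\Ensure $F$, given densely.
\For{$k=\rho,\dots,m-1$}
  \State $\Phi_0\gets F^{[k]}$.
  \For{$j=0,\dots,2S^2-1$}
    \ForAll{$(X,A,B,u,v)$ with entries in $\{0,\dots,4S^2\}$}
      \State Compute the matrix $C$ of Lemma~\ref{lem:step} from $\Phi_j$.
      \State $\Phi_{j+1}(X,A,B,u,v)\gets(\text{majority eigenvalue of }C)/(j+1)$.
    \EndFor
    \State Interpolate $\Phi_{j+1}$.
  \EndFor
  \State Compute $F^{[k+1]}$ from \eqref{eq:increment}.
\EndFor
\State \Return $F^{[k]}\Big(X,\begin{pmatrix}I_m&0\end{pmatrix},\begin{pmatrix}X'-X\\0\end{pmatrix}\Big)$ for $k=\max\{m,\rho\}$.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:merge}]
By Lemma~\ref{lem:step} and induction on $k$ and $j$, every $\Phi_j$ and every $F^{[k]}$ is computed correctly. In the last line the product of the two block matrices is $X'-X$, so the output is $F(X,X')$.

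Each stored polynomial has $O((m+\rho)^2)$ variables and degree at most $4S^2$. To compute $C$ we need only the part of degree $h$ in $y$. So we may work modulo monomials of degree more than $h$, in an algebra of dimension $2^{\poly(h)}$. This gives the time bound.

Finally, the zero polynomial is admissible. If $F^{[\rho]}=0$, then the algorithm receives the same input for $F$ as for $0$, and hence $F=0$.
\end{proof}

\section{The Lifting Theorem}\label{sec:lifting}

We keep $S,\Delta,h,\rho$ from Section~\ref{sec:merge}. By adding unused variables, we may assume that $n=2^L\le2S$. At the end we project $\cH$ onto the original coordinates. For $0\le\ell\le L$, write
\[
   \cC_\ell=\cC(2^\ell,S,\Delta),\qquad m_\ell=1+\ell\rho .
\]

\begin{construction}\label{con:G}
Define $G_\ell:\F^{m_\ell\times m_\ell}\to\F^{2^\ell}$ by $G_0(X)=X$ and
\[
   G_{\ell+1}\begin{pmatrix}X&A\\B&*\end{pmatrix}=\big(G_\ell(X),\ G_\ell(X+AB)\big).
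\]
Here $X$ is $m_\ell\times m_\ell$, and the $\rho\times\rho$ block $*$ is ignored. Let $\Gamma=\{0,\dots,2S^2\}$ and
\[
   \cH=G_L\big(\Gamma^{m_L\times m_L}\big).
\]
\end{construction}

By induction, $\deg G_\ell\le2^\ell$. So $f\circ G_\ell$ has degree at most $2S^2$ for $f\in\cC_\ell$. In particular, for $f\in\cC_L$ the values of $f$ on $\cH$ determine $f\circ G_L$ by interpolation. The size of $\cH$ is at most
\begin{equation}\label{eq:size}
   \sigma:=(2S^2+1)^{m_L^2}=\exp\big(O(\rho^2\log^3S)\big)=\exp\!\big((\log S)^{2^{O(\Delta)}}\big).
\end{equation}
One step of the recursion takes a bound $\beta\ge1$ on the entries to at most $(\rho+1)\beta^2$. So each coordinate of a point of $\cH$ has $O(n\log(\rho S))$ bits.

The next lemma is the only place where we use that the leaves are $\roabp$s.

\begin{lemma}\label{lem:cut}
Let $\ell<L$ and $f\in\cC_{\ell+1}$.
\begin{enumerate}
\item Fixing either half of the variables of $f$ to constants gives a member of $\cC_\ell$.
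\item The polynomial $F(X,X')=f(G_\ell(X),G_\ell(X'))$ is admissible, and $F^{[\rho]}=f\circ G_{\ell+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fixing variables does not increase the width of a $\roabp$, which proves the first part. For the second, cut the matrix product of each leaf in the middle. This writes the leaf as $\sum_{t\le S}a_tb_t$, where $a_t$ depends on the first half of the variables and $b_t$ on the second. After composing with $G_\ell$ on each half, the leaf is a two-party leaf of rank at most $S$. Also $\deg F\le2^\ell S\le2S^2$. The last identity is the definition of $G_{\ell+1}$.
\end{proof}

\subsection{PIT}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)}]
We show by induction on $\ell$ that $f\circ G_\ell\ne0$ for every nonzero $f\in\cC_\ell$. For $\ell=0$ this is trivial.

Let $f\in\cC_{\ell+1}$ be nonzero. Choose values $\bb$ for the second half of the variables such that $f(\cdot,\bb)\ne0$. By Lemma~\ref{lem:cut} and the induction hypothesis, there is an $X_0$ with $f(G_\ell(X_0),\bb)\ne0$. So $f(G_\ell(X_0),\cdot)$ is a nonzero member of $\cC_\ell$. A second application of the hypothesis gives $F(X_0,X')\ne0$.

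Thus $F$ is nonzero and admissible. By Theorem~\ref{thm:merge}, $f\circ G_{\ell+1}=F^{[\rho]}\ne0$.

For $\ell=L$, the nonzero polynomial $f\circ G_L$ has degree less than $|\Gamma|$. So it does not vanish on all of $\Gamma^{m_L\times m_L}$.
\end{proof}

\subsection{Reconstruction}

\begin{algorithm}[H]
\caption{\textsc{Evaluate}$(\ell,\ f\circ G_\ell,\ \ba)$}\label{alg:eval}
\begin{algorithmic}[1]
\Require $f\circ G_\ell$, given densely, for some $f\in\cC_\ell$; a point $\ba\in\F^{2^\ell}$.
\Ensure $f(\ba)$.
\If{$\ell=0$}
  \State \Return $(f\circ G_0)(\ba)$.
\EndIf
\State Run \textsc{Unmerge} on $f\circ G_\ell$ to obtain $F(X,X')=f(G_{\ell-1}(X),G_{\ell-1}(X'))$.\label{line:unmerge}
\State Split $\ba$ into its two halves $\ba',\ba''$.
\ForAll{$X_0\in\Gamma^{m_{\ell-1}\times m_{\ell-1}}$}
  \State $\theta(X_0)\gets\textsc{Evaluate}(\ell-1,\ F(X_0,\cdot),\ \ba'')$.\label{line:right}
\EndFor
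\State Interpolate the polynomial $\theta(X)$ from these values.
\State \Return $\textsc{Evaluate}(\ell-1,\ \theta,\ \ba')$.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(ii)}]
We interpolate $f\circ G_L$ from the values on $\cH$ and call Algorithm~\ref{alg:eval} with $\ell=L$. We prove its correctness by induction on $\ell$. The case $\ell=0$ is clear.

Line~\ref{line:unmerge} is correct by Lemma~\ref{lem:cut} and Theorem~\ref{thm:merge}. In Line~\ref{line:right}, the input $F(X_0,\cdot)$ is the composition of $f(G_{\ell-1}(X_0),\cdot)\in\cC_{\ell-1}$ with $G_{\ell-1}$. Hence
\[
   \theta(X_0)=f(G_{\ell-1}(X_0),\ba'').
\]
The interpolated polynomial $\theta$ is therefore the composition of $f(\cdot,\ba'')\in\cC_{\ell-1}$ with $G_{\ell-1}$. The final call returns $f(\ba',\ba'')$.

Each call makes at most $\sigma+1$ recursive calls, with $\sigma$ as in \eqref{eq:size}. Apart from these it spends time $S^{O(m_L^2)}2^{\poly(h)}$. The recursion has depth $L\le\log(2S)$. The total time is
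\[
   (\sigma+1)^{L+1}\,S^{O(m_L^2)}\,2^{\poly(h)}=\exp\!\big((\log S)^{2^{O(\Delta)}}\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(iii)}]
Let $T_0\ge2$ bound the number of steps in part (ii), including the steps that read the input. That algorithm is correct over every field of characteristic zero. For the analysis, consider its run over $\F(x_1,\dots,x_n)$ at the point $\ba=(x_1,\dots,x_n)$. This run outputs $f$. Write each of its values as a quotient of polynomials, using the usual rules for fractions without cancellation. All numerators and denominators then have degree at most $2^{T_0}$.

Now choose $\ba$ uniformly from $[2^{3T_0}]^n$. By the Schwartz--Zippel lemma, with probability at least $3/4$ none of the at most $2T_0$ nonzero numerators and denominators vanishes at $\ba$. In that case the run at $\ba$ takes the same branches as the symbolic run.

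Run the algorithm at $\ba$ and record its arithmetic operations. The result is a straight-line program with divisions that computes $f$ as a rational function. None of its divisors vanishes at $\ba$. Following Strassen~\cite{Str73}, expand each value as a power series around $\ba$ and keep its homogeneous parts of degree at most $S$. This gives a division-free circuit for $f$ of size $T_0\cdot\poly(S)$.
\end{proof}

\begin{remark}[Bit complexity]\label{rem:bits}
Let $\F=\Q$. Suppose that the coefficients of $f$ and the coordinates of $\ba$ can be written with a common denominator using $b$-bit integers. Every polynomial stored by Algorithms~\ref{alg:merge} and~\ref{alg:eval} is obtained directly from $f$ by explicit substitutions and by extracting a coefficient of $z$. So its coefficients have $\poly(T,b)$ bits, and sizes do not accumulate along the recursion. The remaining steps are interpolation, linear algebra and univariate gcds. Hence part (ii) has bit complexity $\poly(T,b)$.
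\end{remark}

\begin{remark}[Border]\label{rem:border}
Apart from the degree bound, the proofs of (i) and (ii) use the assumption on $f$ only through inequalities $\rank M(g)<R/2$, in which $g$ depends linearly on $f$. These conditions are Zariski closed. So (i) and (ii) hold, with the same set and the same algorithm, for the closure of $\cC(n,S,\Delta)$ in the space of polynomials of degree at most $S$.
\end{remark}

\section{Applications}\label{sec:applications}

\subsection{Algebraic branching programs}

\begin{proof}[Proof of Corollary~\ref{cor:powers}]
Rename the variables so that the common order is $x_1,\dots,x_n$. The polynomial \eqref{eq:model} has a circuit over $\roabp$s with $2r+1$ gates and product-depth $1$. Its degree is at most $nd\delta$. Apply Theorem~\ref{thm:main} with $S=\max\{4,2r+1,w,nd\delta\}$.
\end{proof}

The same proof allows a different exponent in each summand. It also applies to sums of arbitrary products $\sum_{i\le r}\prod_{j\le d}f_{i,j}$ of such $\roabp$s. An any-order $\roabp$ is in particular a $\roabp$ in the order $x_1,\dots,x_n$, so for that class no information about the order is needed.

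A quasipolynomial increase in $S$ leaves $T$ quasipolynomial. A $k$-pass branching program of width $w$ has a $\roabp$ of width $w^{2k}$ in the same order~\cite{AFSSV18}. So the leaves may also make polylogarithmically many passes over the variables, in the common order.

\subsection{Sparse polynomials and small-depth circuits}

A polynomial with $s$ monomials has a $\roabp$ of width $O(s)$ in every order. In particular, a single variable is an allowed leaf. Theorem~\ref{thm:main} therefore gives the following.

\begin{corollary}
Fix $\Delta$. Let $f$ be as in \eqref{eq:model}, where each $f_i$ has degree at most $D$ and has an ordinary circuit of size $s$ and product-depth $\Delta$. For all $r,d,s,D$, the conclusions of Theorem~\ref{thm:main} hold with $T=\exp(\polylog(nrdsD))$.
\end{corollary}

This covers sums of powers of sparse polynomials, with no separate bound on the individual degree. It also covers the depth-$5$ and depth-$6$ families of \cite{KST26}, with every fan-in allowed to be polynomial.

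\end{document}
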